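# The Batchelor–Green theory of flowing suspensions: a derivation from the N-particle dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ inertialess rigid spheres moving in a three-dimensional Stokes fluid, with exact many-body hydrodynamics and lubrication. They start from a hard-sphere Gibbs distribution, with no separation assumption. Their volume fraction $\phi$ may be as large as an inverse power of $\log N$. On any finite time interval, we prove that the pair distribution solves the Liouville equation of Batchelor and Green. We also prove that the velocity and density are given, up to $o(\phi^2)$, by a continuum model whose $\phi^2$ viscosity depends on the deformation history through this pair distribution.

## 1. Introduction and results

Einstein found that a dilute suspension of spheres has relative viscosity $1+\frac52\phi$. The next order is the subject of the theory of Batchelor and Green [1, 2], which has two parts. First, the $\phi^2$ coefficient is a renormalized two-sphere integral against the pair distribution $g$. Second, $g$ is produced by the flow, through a two-sphere Liouville equation. The second part makes the suspension non-Newtonian, and it is the source of their coefficient $7.6$.

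### 1.1 Previous results

*Frozen particles.* Gérard-Varet and Hillairet [3] and Gérard-Varet and Mecherbet [4] identified the $\phi^2$ term for prescribed positions satisfying
$$\min_{i\ne j}|X_i-X_j|\ge cN^{-1/3}.\tag{Sep}$$
Gérard-Varet [5] and Duerinckx and Gloria [6] justified the Batchelor–Green integral for prescribed random configurations. The memoir [6] also treats higher orders.

*Moving particles.* Höfer [7] and Mecherbet [8] derived the leading-order transport–Stokes system. At that order, [9] allows weaker separation and [10] treats specially prepared close pairs. The most accurate result for spheres is due to Höfer and Schubert [11]. Assuming (Sep) and $\phi\log N\to0$, they derive Einstein's correction with an error $O(\phi^2|\log\phi|)$ plus discretization errors. Duerinckx [12] and Gérard-Varet and Höfer [13] obtain first-order results for non-spherical particles, again under (Sep) and logarithmic diluteness.

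None of these dynamical results identifies the $\phi^2$ term. Moreover, (Sep) excludes the close encounters on which the Batchelor–Green theory rests. The review [14] states that "coupling homogenization to microstructure dynamics remains an open problem even in the semi-dilute regime". We carry out this coupling at order $\phi^2$, without (Sep).

### 1.2 The particle system

Let $\mathbb T^3=\mathbb R^3/\mathbb Z^3$ and let $D$ be the symmetric gradient. Let $H$ be the space of mean-zero, divergence-free $H^1$ fields, with
$$\langle u,v\rangle=\int\nabla u:\nabla v=2\int Du:Dv$$
and norm $\|\cdot\|$. The particles are $B_i=B(X_i,a)$. Put
$$\phi=\tfrac{4\pi}3Na^3,\qquad \rho_N=\tfrac1N\sum_i\delta_{X_i},\qquad X_{ij}=X_i-X_j .$$
We write $h^a$ for the convolution of $h$ with the normalized indicator of $B(0,a)$.

Fix a smooth force $f(t,x)$, a total buoyant weight $\mathbf b\in\mathbb R^3$ (possibly zero), and a smooth probability density $\rho^{\rm in}$. The velocity $u_N\in H$ satisfies $Du_N=0$ on every $B_i$, and
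$$\langle u_N,v\rangle=\int(f+\mathbf b\rho_N^a)\cdot v\quad\text{for all }v\in H\text{ with }Dv=0\text{ on }\textstyle\bigcup_iB_i,\qquad \dot X_i=u_N(X_i).\tag{1}$$
This is the weak form of the Stokes equations with no slip and with balance of forces and torques. It is a smooth ODE until two spheres touch. The initial centres have law
$$\mathcal Z^{-1}\prod_i\rho^{\rm in}(x_i)\prod_{i<j}\mathbf 1_{|x_i-x_j|>2a}\,dx.\tag{2}$$
Its one-particle marginal is denoted by $\rho_N^{\rm in}$.

### 1.3 The continuum model

Define $\mathsf u[\rho]\in H$ by $\langle\mathsf u[\rho],v\rangle=\int(f+\mathbf b\rho)\cdot v$ for all $v\in H$. The leading-order system is
$$\partial_t\rho_0+u_0\cdot\nabla\rho_0=0,\qquad u_0=\mathsf u[\rho_0],\qquad\rho_0(0)=\rho^{\rm in}.\tag{3}$$
It has a global smooth solution, because the conserved norm $\|\rho_0\|_\infty$ controls $\|\nabla u_0\|_\infty$. Let $\Phi_t$ be the flow of $u_0$.

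Now place unit spheres at $0$ and $z$ in $\mathbb R^3$, with $|z|>2$. Let $A$ be a trace-free matrix with symmetric part $E$. Let $w_{z,E}$ be the divergence-free $\dot H^1$ field of least energy with $Dw_{z,E}=E$ on both balls. With $s=20\pi/3$, define
$$V(z,A)=Az-w_{z,E}(z)+w_{z,E}(0),\qquad \int_{\mathbb R^3}\nabla w_{z,E}:\nabla w_{z,E'}=2s\,E':(1+\mathcal M(z))E.\tag{4}$$
Thus $V$ is the relative velocity of two free spheres in the flow $Ax$. The tensor $\mathcal M$ is their relative excess stresslet, and it acts on symmetric trace-free matrices. Both are smooth on $\{|z|>2\}$.

The pair distribution $g(t,x,z)$ solves
$$\partial_tg+u_0\cdot\nabla_xg+\operatorname{div}_z\big(V(z,\nabla u_0)\,g\big)=0\quad(|z|>2),\qquad g|_{t=0}=1.\tag{5}$$
Let $\chi$ be a smooth radial cutoff, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Put $\chi_R=\chi(\cdot/R)$ and
$$\mu_2(t,x)=\frac52+\frac{15}{8\pi}\lim_{R\to\infty}\int_{|z|>2}\chi_R(z)\,\mathcal M(z)\,g(t,x,z)\,dz.\tag{6}$$
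Section 3 shows that (5) needs no boundary condition and that $\mu_2$ is well defined and continuous. The effective system is
$$\begin{gathered}\partial_t\bar\rho+\operatorname{div}(\bar\rho\bar u)=0,\qquad\bar\rho(0)=\rho^{\rm in}_N,\\ -2\operatorname{div}\Big[\big(1+\tfrac52\phi\bar\rho+\phi^2\bar\rho^2\mu_2\big)D\bar u\Big]+\nabla\bar p=f+\mathbf b\bar\rho,\end{gathered}\tag{7}$$
where the last equation is tested against $H$. For small $\phi$, weak solutions $\bar\rho\in L^\infty$, $\bar u\in L^\infty(0,T;H)$ exist by the usual compactness argument for density-dependent viscosity [15, 16]. The theorem applies to any of them. If $\rho^{\rm in}=1$, then $\bar\rho\equiv1$ and (7) is a linear Stokes equation.

### 1.4 Main theorem

**Theorem.** *There is an absolute constant $m$ with the following property. Fix any $T<\infty$, and let $N\to\infty$ with*
$$N^{-1/100}\le\phi\le(\log N)^{-m}.\tag{8}$$
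*With probability tending to one, (1)–(2) has a solution without contacts on $[0,T]$. Moreover, the following limits hold in probability.*

**(i) Microstructure.** *For every bounded continuous $\psi$ on $\mathbb T^3\times\{|z|>2\}$ that vanishes for large $|z|$,*
$$\sup_{t\le T}\Big|\frac1{N^2a^3}\sum_{i\ne j}\psi\Big(X_i,\frac{X_{ij}}a\Big)-\iint\psi\,\rho_0^2\,g\,dx\,dz\Big|\to0 .$$

**(ii) Rheology.** *With $W_1$ the Wasserstein distance,*
$$\phi^{-2}\sup_{t\le T}\Big(\|u_N-\bar u\|_{L^1}+W_1(\rho_N,\bar\rho)\Big)\to0 .$$

Section 8 recovers the steady coefficient of Batchelor and Green as the long-time limit of (6), using classical properties of the two-sphere mobilities. The theorem does not use those properties.

As in [11–13], $\phi$ must vanish logarithmically. Our exponent $m$ is larger than theirs and is not optimized. The limit $N\to\infty$ at fixed $\phi$ remains open. The lower bound in (8) keeps the sampling noise below $\phi^2$.

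*Method.* We make no attempt to control the minimal distance. We propagate only the number of centres in balls of radius $N^{-1/3}$. This suffices because the disturbance created by a cluster is polynomial in its cardinality, uniformly in the gaps. The centres are transported exactly by the divergence-free field $u_N^a$, and this field turns out to be Lipschitz above a scale only slightly larger than $a$. The projection formalism is that of the method of reflections, as used in [11].

## 2. Conventions and initial data

Put $\ell=\log N$, $\varepsilon=N^{-1/3}$, $\eta=\phi^{1/9}$ and $d=a/\eta$. Then
$$a\asymp\eta^3\varepsilon,\qquad d\asymp\eta^2\varepsilon,\qquad Nd^3\asymp\eta^6,\qquad \varepsilon\le\phi^{33}.\tag{9}$$
Constants in $\lesssim$ and $O(\cdot)$ depend only on $T,f,\mathbf b,\rho^{\rm in}$. We write $A\preceq B$ or $A=\tilde O(B)$ if $|A|\lesssim\ell^kB$ for an absolute exponent $k$. Finitely many exponents occur, and none depends on $m$. We choose $m$ so that $\ell^k\eta^{1/4}\to0$ for all of them.

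Throughout, $N$ is large, multiple sums run over distinct indices, and $r_{ij}=|X_{ij}(0)|$. Small elements of $\mathbb T^3$ are identified with vectors.

The periodic Stokes Green function $G$ differs from the Oseen tensor by a smooth function near $0$. Hence $|\nabla^kG(x)|\lesssim|x|^{-1-k}$, and bounded forces produce $C^{1,2/3}$ flows.

For a symmetric trace-free field $\sigma$, let $\mathcal T\sigma=Dh$, where $h\in H$ solves $\langle h,v\rangle=\int\sigma:Dv$. This Calderón–Zygmund operator is bounded on $L^p$ for $1<p<\infty$. The symbol of $2\mathcal T$ is a rank-two projection in a five-dimensional space. By isotropy its spherical mean is $2/5$, so
$$\mathcal T\sigma=\tfrac15\sigma+\mathrm{p.v.}\,\mathcal K*\sigma.\tag{10}$$
The kernel $\mathcal K$ is even and symmetric. Near $0$ it differs by a smooth function from the whole-space kernel $\mathcal K_0$, which is homogeneous of degree $-3$ and has zero spherical means.

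**Lemma 1.** *Under the law (2):*

(a) *For fixed $n$, the $n$-particle marginal equals $(1+O(\phi))\prod_{i\le n}\rho^{\rm in}(x_i)$ on non-overlapping configurations.*

(b) *If $|k(x,y)|\le|x-y|^{-3}\mathbf 1_{|x-y|>2a}$, then*
$$\mathbb E\Big|N^{-2}\sum_{i,j}k(X_i,X_j)-\iint k\,\rho^{\rm in}\otimes\rho^{\rm in}\Big|^2\preceq\phi.$$

(c) *The following event $\mathcal G$ has probability tending to one: every ball of radius $\varepsilon$ contains at most $\ell$ centres, and*
$$W_1(\rho_N(0),\rho_N^{\rm in})\le N^{-1/5},\qquad\sum_{i,j}r_{ij}^{-3}\le\ell^2N^2,\qquad\sum_{i,j,k}r_{ij}^{-3}r_{ik}^{-3}\le\ell^3N^3.\tag{11}$$

*Proof.* (a) Given all other centres, $X_i$ has density $\rho^{\rm in}$, restricted to the complement of a set of measure $O(\phi)$ and renormalized. So, given any subfamily of the other centres, its density is at most $(1+C\phi)\rho^{\rm in}$.

Now condition on $X_1,\dots,X_{n-1}$. By a union bound, a given point $x$ lies within $2a$ of one of $X_{n+1},\dots,X_N$ with probability $O(\phi)$. Thus the conditional density of $X_n$ is at least $(1-C\phi)\rho^{\rm in}(x)$ at each $x$ not excluded by $X_1,\dots,X_{n-1}$.

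(b) Let $I=O(\ell)$ be the integral. By (a), the normalized sum has mean $I+O(\phi\ell)$. In its second moment, the terms with four distinct indices give $I^2+O(\phi\ell^2)$. Those with three give $O(\ell^2/N)$. Those with two give $O(N^{-2}a^{-3})=O(\phi)$.

(c) A given ball of radius $2\varepsilon$ contains $n$ or more centres with probability at most $C^n/n!$. This is $o(1/N)$ for $n>\ell$, and we take a union bound over $O(N)$ balls. The last two bounds in (11) follow from (a) and Markov's inequality.

For $W_1$ we use Dobrushin's contraction argument. Let $P_i$ resample $X_i$ given the other centres, and let $P=N^{-1}\sum_iP_i$. Let $\operatorname{osc}F$ be the largest oscillation of $F$ in a single variable. Moving $X_j$ changes the conditional law of $X_i$ by $O(\phi/N)$ in total variation. Since $P_jF$ does not depend on $X_j$,
$$\operatorname{osc}PF\le(1-\tfrac1N)(1+\tfrac{C\phi}N)\operatorname{osc}F\le(1-\tfrac1{2N})\operatorname{osc}F.$$
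The $P_i$ are orthogonal projections in $L^2(\mathbb P)$, so
$$\operatorname{Var}F=\sum_{n\ge0}\frac1N\sum_i\mathbb E\big[(1-P_i)F\cdot(1-P_i)P^nF\big]\le2N(\operatorname{osc}F)^2.$$
Applied to Fourier coefficients, this gives $\mathbb E\|\rho_N(0)-\rho_N^{\rm in}\|_{H^{-2}}^2\lesssim1/N$. Mollifying Lipschitz test functions at scale $N^{-1/4}$ then gives $\mathbb EW_1\lesssim N^{-1/4}$. ∎

## 3. Stokes flow around a few spheres

Fix a configuration without contacts. For an index set $J$, let $Q_J$ be the orthogonal projection of $H$ onto
$$\{v:\ Dv=0\text{ on }B_i\text{ for all }i\in J\}^\perp .$$
Thus $Q_Jv$ is the field of least norm having the same strain as $v$ on these balls. Write $Q$ when $J$ contains all indices. Put
$$r_J(x)=\min_{i\in J}|x-X_i|,\qquad\Omega_J=\{r_J<4|J|a\}.$$
The same definitions apply in $\mathbb R^3$, with $\dot H^1$ in place of $H^1$.

Every $q=Qh$ splits as $\sum_iq_i$ with $q_i\in\operatorname{ran}Q_i$. Indeed, solenoidal extension gives bounded operators $L_i$ on $H$ such that $DL_iv=Dv$ on $B_i$ and $DL_iv=0$ on the other balls, and we take $q_i=L_i^*q$. No bound on $L_i$ will be used. Let $q_J=\sum_{i\in J}q_i$. Since $Q_Jq=Q_Jh$,
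$$q_J=Q_J(h-q_{J^c}).\tag{12}$$

**Lemma 2.** *Let $n=|J|$, with $na\le1/100$ in the periodic case. The following hold uniformly in the gaps.*

(a) $\|Q_Jv\|\lesssim n^{5/2}a^{3/2}\|\nabla v\|_{L^\infty(\Omega_J)}$.

(b) *If $h\in\operatorname{ran}Q_J$, $r_J(x)\ge8na$ and $0\le k\le2$, then $|\nabla^kh(x)|\lesssim n^{5/2}a^{3/2}\|h\|\,r_J(x)^{-2-k}$.*

(c) *For every $h\in H$, $|h^a|\lesssim a^{-1/2}\|h\|$ and $|\nabla h^a|\lesssim a^{-3/2}\|h\|$.*

*Proof.* (a) A component $\mathcal C$ of $\bigcup_{i\in J}B(X_i,2a)$ lies in $B(c,4na)\subset\Omega_J$, where $c$ is any of its centres. On this ball, $v-v(c)$ is the curl of
$$\psi(x)=\int_0^1\tau\,\big(v(c+\tau(x-c))-v(c)\big)\times(x-c)\,d\tau .$$
Take $\theta$ supported in $\mathcal C$ and equal to $1$ on its spheres, with $|\nabla^k\theta|\lesssim a^{-k}$. The field
$$\operatorname{curl}(\theta\psi)=\theta\,(v-v(c))+\nabla\theta\times\psi$$
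has the same strain as $v$ on these spheres. Its gradient is $O(n^2\|\nabla v\|_{L^\infty(\Omega_J)})$. Sum over the components, whose total volume is $O(na^3)$, and use minimality.

(b) For a smooth force $F$ supported near $x$, we have $\int h\cdot F=\langle h,Q_J(G*F)\rangle$. Apply (a), and let $F$ tend to a $k$-th derivative of a point force at $x$.

(c) Use the embedding $H\subset L^6$ and Hölder's inequality. ∎

**Lemma 3.** *Let $A,A'$ be trace-free matrices of size $O(1)$, with symmetric parts $E,E'$. Let $h,h'\in H$ and $a^{3/2}\le\kappa\lesssim1$.*

(a) *If $|\nabla h-A|+|\nabla h'-A'|\le\kappa$ on $\Omega_{\{i\}}$, then $\langle Q_ih,h'\rangle=sa^3E':E+O(\kappa a^3)$.*

(b) *Let $J=\{i,j\}$, $|X_{ij}|\le d$ and $z=X_{ij}/a$. Under the same hypothesis on $\Omega_J$,*
$$\langle Q_Jh,h'\rangle=2sa^3E':(1+\mathcal M(z))E+O(\kappa a^3),$$
$$(Q_Jh)^a(X_i)-(Q_Jh)^a(X_j)=a\,(Az-V(z,A))+O(\kappa a).$$

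(c) *Let $r=|X_{ij}|\ge16a$. If $|\nabla h-A|\le\kappa$ on $\Omega_{\{j\}}$ and $|\nabla h'-A'|\le\kappa$ on $\Omega_{\{i\}}$, then*
$$\langle Q_jh,Q_ih'\rangle=s^2a^6E':\mathcal K(X_{ij})E+O\big(a^6r^{-3}(\kappa+a/r)\big).$$

(d) *For all $|z|>2$, $|V(z,A)-Az|\lesssim|A|$ and $\mathcal M(z)=-s\mathcal K_0(z)+O(|z|^{-4})$.*

*Proof.* (a), (b). Let $w$ be the whole-space minimizer with strain $E$ on the one or two balls. For one ball, the classical explicit solution has energy $sa^3|E|^2$ (see [3, §2]). For two balls, $w$ is a rescaling of $w_{z,E}$.

Cut $w$ off solenoidally between distances $1/4$ and $1/3$ from $X_i$. By Lemma 2 in $\mathbb R^3$, this gives $\tilde w\in H$ with $\|\nabla(\tilde w-w)\|_{L^2(\mathbb R^3)}\lesssim a^3$.

Let $v\in H$ be rigid on the balls. Extend $v|_{B(X_i,1/3)}$ to a solenoidal field on $\mathbb R^3$ of norm $O(\|v\|)$. This extension is orthogonal to $w$, so $|\langle\tilde w,v\rangle|\lesssim a^3\|v\|$. Hence $\|\tilde w-Q_J\tilde w\|\lesssim a^3$.

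If $\lambda\in H$ has gradient $A$ on $\Omega_J$, then $Q_J\lambda=Q_J\tilde w$. Lemma 2(a), applied to $h-\lambda$, therefore gives $\|Q_Jh-\tilde w\|\lesssim\kappa a^{3/2}$. The claims follow from $\langle Q_Jh,h'\rangle=\langle Q_Jh,Q_Jh'\rangle$, from (4), and from Lemma 2(c).

(c) Let $\Gamma\in H$ agree on $\Omega_{\{j\}}$ with the flow generated by the point stress $E'\delta_{X_i}$. The strain of that flow is $\mathcal K(\cdot-X_i)E'$. As in Lemma 2(b), $E':D(Q_jh)(X_i)=\langle Q_jh,\Gamma\rangle$. Part (a), applied to $h$ and $r^3\Gamma$, gives
$$E':D(Q_jh)(X_i)=sa^3E':\mathcal K(X_{ij})E+O\big(a^3r^{-3}(\kappa+a/r)\big).$$
By Lemma 2(b), the gradient of $(r/a)^3Q_jh$ is bounded on $\Omega_{\{i\}}$ and oscillates there by $O(a/r)$. Apply (a) to this field and $h'$.

(d) The first bound and the boundedness of $\mathcal M$ follow from Lemma 2(a),(c). For large $|z|$, work in $\mathbb R^3$ with $a=1$. There (a) and (c) hold with $\mathcal K_0$ and with no lower bound on $\kappa$.

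Take $h=Ex$ and $h'=E'x$ near the balls, and split $w_{z,E}=q_1+q_2$. By (12) and Lemma 2, $\|q_k\|\lesssim1$ and $\|q_k-Q_kh\|\lesssim|z|^{-3}$. Hence
$$\langle w_{z,E},h'\rangle=2sE':E-\langle q_2,Q_1h'\rangle-\langle q_1,Q_2h'\rangle=2sE':E-2s^2E':\mathcal K_0(z)E+O(|z|^{-4}).\qquad∎$$

The next lemma tests the equation against a lubrication profile. This idea comes from the no-collision results of Hillairet and collaborators [17, 18].

**Lemma 4.** (a) *Let (1) have a solution without contacts on $[0,t_*)$, where $t_*<\infty$. Then $X(t_*)=\lim_{t\to t_*}X(t)$ exists. If all components of $\bigcup_i\overline{B_i}(t_*)$ have diameter less than $1/4$, there is no contact at time $t_*$.*

(b) *If $A(t)$ is continuous and trace-free, solutions of $\dot z=V(z,A(t))$ do not reach $|z|=2$ in finite time.*

*Proof.* In this proof, constants may depend on $N$, $a$ and the solution, but not on $t$.

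(a) Since $\|u_N\|$ is bounded, so are the velocities, and $X(t_*)$ exists. Suppose that a component with index set $J$ contains contacts, and lift it to $\mathbb R^3$. We construct a test field equal to the constant $X_i$ on $B_i$ for each $i\in J$. Such a field opens all gaps of the component at once.

Let $t$ be close to $t_*$. For each pair $ij$ of $J$ that touches at $t_*$, let $\delta=\delta_{ij}=|X_{ij}|-2a$, and let $m_{ij}$ be the midpoint. Fix $r_0\ll a$ such that the balls $B(m_{ij},5r_0)$ are disjoint and meet no third sphere.

In such a ball, use coordinates $(x',x_3)$ centred at $m_{ij}$, with $e_3=X_{ij}/|X_{ij}|$. The fluid occupies
$$|x_3|<\gamma:=\delta/2+a-\sqrt{a^2-|x'|^2}\asymp\delta+|x'|^2 .$$
We call its part with $|x'|<r_0$ the *neck*. Define a $C^{1,1}$ function $\zeta$ by $\zeta=\frac32(x_3/\gamma)-\frac12(x_3/\gamma)^3$ in the fluid, $\zeta=1$ on $B_i$, and $\zeta=-1$ on $B_j$.

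Choose potentials $\psi_i$, locally bounded in $C^2$, with $\operatorname{curl}\psi_i=X_i$ and $\psi_i=\frac12X_i\times(x-m_{ij})$ on each $B(m_{ij},4r_0)$. They are obtained by adding gradients of cut-off linear functions to $\frac12X_i\times x$.

Outside the balls $B(m_{ij},r_0)$, the spheres of $J$ stay a fixed distance from each other and from all other spheres. A partition of unity therefore gives a field $\psi$, supported near the component, such that:

- $\psi=\psi_i$ on $B_i$ for $i\in J$, and $\psi=0$ on the other spheres;
- $\psi=\frac{1+\zeta}2\psi_i+\frac{1-\zeta}2\psi_j$ on $B(m_{ij},2r_0)$;
- $\psi$ and its first two derivatives are bounded outside the necks.

Then $v=\operatorname{curl}\psi$ is admissible in (1). In a neck, $v=\text{const}+\frac12|X_{ij}|W$, where
$$W=\big(\zeta+\tfrac12x'\cdot\nabla'\zeta\big)e_3-\tfrac12\,\partial_3\zeta\,x'.$$
Thus $\|v\|_{L^1}$ is bounded. We have $\partial_3W'=\frac32x_3x'\gamma^{-3}$. All other entries of $\nabla W$ are $O(1/\gamma)$, so their squared $L^2$ norm in the neck is $O(|\log\delta|)$.

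Integrate the main term by parts in $x_3$. The boundary terms vanish, because $x'\cdot u_N'$ has zero mean on each circle $|x'|=r$ of a rigid sphere. By incompressibility, the outward flux of $u_N$ through the fluid part of $\{|x'|=r\}$ is $-\pi r^2\dot\delta$. Hence
$$\int_{\rm neck}\partial_3u_N'\cdot\partial_3W'=\frac{3\pi}2\,\dot\delta\int_0^{r_0}\frac{r^3\,dr}{\gamma^3}.$$
Equation (1) now gives
$$\Big|\sum_{ij}\Lambda(\delta_{ij})\dot\delta_{ij}\Big|\le C\Big(1+\sum_{ij}|\log\delta_{ij}|\Big)$$
for a function $\Lambda(\delta)\asymp1/\delta$. So $L=\sum_{ij}\int_{\delta_{ij}}^a\Lambda\asymp\sum_{ij}\log(a/\delta_{ij})$ satisfies $|\dot L|\le C(1+L)$. Thus $L$ stays bounded, a contradiction.

(b) Use the same compactly supported test field for the flow $A(t)x-w_{z,E}$. By Lemma 2, the gradient of this flow is bounded in $L^2_{\rm loc}$. ∎

**Definition of $g$ and $\mu_2$.** Let $Z_t(y,z)$ solve $\partial_tZ=V(Z,\nabla u_0(t,\Phi_ty))$ with $Z_0=z$. By Lemmas 3(d) and 4(b), used in both time directions, $Z_t(y,\cdot)$ is a diffeomorphism of $\{|z|>2\}$, and
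$$Z_t(y,z)=\nabla\Phi_t(y)z+O(1).\tag{13}$$
The solution of (5) is given by characteristics: $g(t,\Phi_ty,z)\,dz$ is the image of Lebesgue measure under $Z_t(y,\cdot)$.

For large $R<R'$, Lemma 3(d) and (13) give
$$\int(\chi_{R'}-\chi_R)\mathcal Mg\,dz=-s\int\big((\chi_{R'}-\chi_R)\mathcal K_0\big)(\nabla\Phi_t\,z)\,dz+O(1/R)=O(1/R),$$
because $\mathcal K_0$ has zero spherical means. So the limit (6) is uniform, and $\mu_2$ is continuous on $[0,T]\times\mathbb T^3$.

## 4. The suspension stays dilute

Let $\hat u=\mathsf u[\rho_N^a]$ and $q=Q\hat u$. Then $u_N=\hat u-q$.

Call a configuration *dilute* if every closed ball of radius $\varepsilon$ contains at most $\ell^2$ centres. In that case, summing over cubes of side $\varepsilon$ gives, for $0<\lambda\le\varepsilon\le\tau$,
$$\sum_j(\lambda+|x-X_j|)^{-3}\preceq\lambda^{-3},\qquad\sum_{|x-X_j|\le\tau}(\lambda+|x-X_j|)^{-2}\preceq\lambda^{-2}+N\tau.\tag{14}$$
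A *cluster* is a component of the graph that joins $i$ and $j$ when $|X_{ij}|\le d$. Since $\ell^2d<\varepsilon$, a cluster of a dilute configuration has at most $\ell^2$ elements.

**Proposition 5.** *Suppose that the configuration is dilute, has no contacts, and satisfies $\|\nabla\hat u\|_\infty\lesssim1$. Then, for every cluster $J$,*
$$\|q_J\|\preceq a^{3/2},\qquad|\nabla q_{J^c}|\preceq\eta^3\ \text{ on }\{r_J\le d/2\}.\tag{15}$$
*Moreover, for all $x$ and $y$,*
$$|q^a(x)|\preceq\phi,\qquad|q^a(x)-q^a(y)|\preceq a+\eta^3|x-y|.\tag{16}$$

*Proof.* Let $M=\max_Ja^{-3/2}\|q_J\|$. The set $\{r_J\le d/2\}$ contains $\Omega_J$ and is at distance at least $d/2$ from all other clusters. On this set, Lemma 2(b) and (14) give
$$|\nabla q_{J^c}|\preceq Ma^3d^{-3}=M\eta^3 .$$
By (12) and Lemma 2(a), $M\preceq1+\eta^3M$. Absorbing the last term proves (15).

By Lemma 2(b),(c),
$$|\nabla^kq_J^a|\preceq a^3(a+r_J)^{-2-k},\qquad k=0,1 .$$
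With (14), this gives $|q^a|\preceq a+\phi\lesssim\phi$.

Next, integrate $\nabla q^a$ along a segment of length at most $\varepsilon$. Each of the $\tilde O(1)$ clusters within distance $\varepsilon$ of the segment contributes $\tilde O(a)$. The others contribute $\tilde O(a^3\varepsilon^{-2})=\tilde O(a)$ in total. Longer segments are subdivided, using $a/\varepsilon\asymp\eta^3$. ∎

The field $u_N^a$ is $C^1$ and divergence-free. Let $\Psi_t$ be its volume-preserving flow. Since $u_N$ is affine on $B_i$, we have $X_i(t)=\Psi_t(X_i(0))$ exactly. Define
$$\tilde\rho=\rho_N^{\rm in}\circ\Psi_t^{-1},\qquad\tilde u=\mathsf u[\tilde\rho],\qquad Y_i=\Phi_t(X_i(0)),\qquad\xi_i=X_i-Y_i .$$
Then $\|\tilde u\|_{C^{1,2/3}}\lesssim1$, and $Y_{ij}=Y_i-Y_j$ satisfies $|Y_{ij}|\asymp r_{ij}$.

**Proposition 6.** *On $\mathcal G$, the hypotheses of Proposition 5 hold throughout $[0,T]$, and*
$$W_1(\rho_N,\tilde\rho)\lesssim N^{-1/5},\qquad\|\hat u-\tilde u\|_{C^1}\le\phi^3,\tag{17}$$
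$$\|\Psi_t-\Phi_t\|_\infty+\|\tilde\rho-\rho_0\|_\infty+\|\hat u-u_0\|_{C^1}\preceq\phi,\tag{18}$$
$$r_{ij}\preceq|X_{ij}|\preceq r_{ij},\qquad|\xi_i-\xi_j|\preceq a+\eta^3r_{ij}.\tag{19}$$

*Proof.* Let $t_*\le T$ be the supremum of the times up to which the solution has no contacts, is dilute, and satisfies $W_1(\rho_N,\tilde\rho)\le N^{-1/6}$.

For $t<t_*$, split $\nabla G$ smoothly at scale $\tau=N^{-1/24}$. Use (14) for the inner part and the $W_1$ bound for the outer part. By (8),
$$\|\nabla(\hat u-\tilde u)\|_\infty\preceq(Na^2)^{-1}+\tau+\tau^{-3}N^{-1/6}\lesssim\phi^4.$$
This proves the second bound in (17), so Proposition 5 applies. Since $u_N^a=\hat u^a-q^a$,
$$|u_N^a(x)-u_N^a(y)|\le C|x-y|+\tilde O(a),$$
with no logarithm in $C$. Gronwall's lemma gives
$$C^{-1}|x-y|-\tilde O(a)\le|\Psi_tx-\Psi_ty|\le C|x-y|+\tilde O(a).\tag{20}$$

Centres lying in one $\varepsilon$-ball at time $t$ therefore started in a ball of radius $C\varepsilon$. There are only $O(\ell)$ of them. Pushing forward an optimal initial coupling also gives $W_1(\rho_N,\tilde\rho)\lesssim N^{-1/5}$.

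Both bounds persist at $t_*$ and strictly improve the assumed ones. The first implies that components of touching spheres at $t_*$ have diameter $O(\ell a)$. By Lemma 4, there are no contacts at $t_*$. By continuation, $t_*=T$.

Since $\rho_0$ is Lipschitz,
$$|\tilde\rho-\rho_0|(\Psi_ty)\le|\rho_N^{\rm in}-\rho^{\rm in}|(y)+|\rho_0(\Phi_ty)-\rho_0(\Psi_ty)|\lesssim\phi+\|\Psi_t-\Phi_t\|_\infty .$$
Also $\|\tilde u-u_0\|_{C^1}\lesssim\|\tilde\rho-\rho_0\|_\infty$ and $\|u_N^a-\tilde u\|_\infty\preceq\phi$. Gronwall's lemma gives (18).

The first part of (19) follows from (20), because distances between centres always exceed $2a$. For the second part, note that by (16) and (18) the increments of $u_N^a-u_0$ are $\tilde O(a+\eta^3|x-y|)$. Hence
$$|\dot\xi_i-\dot\xi_j|\le C|\xi_i-\xi_j|+C|\xi_j||Y_{ij}|+\tilde O(a+\eta^3r_{ij}).$$
Since $|\xi_j|\preceq\phi$, Gronwall's lemma concludes the proof. ∎

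From now on we work on $\mathcal G$. By (11) and (19), at all times,
$$\sum_{i,j}|X_{ij}|^{-3}\preceq N^2,\qquad\sum_{i,j,k}|X_{ij}|^{-3}\mathbf 1_{|X_{ik}|\le d}\preceq N^3d^3\asymp\eta^6N^2.\tag{21}$$

## 5. The motion of pairs

Call $(i,j)$ *close* if $r_{ij}\le a\eta^{-1/2}$. By (19), a close pair satisfies $|X_{ij}|\le d/2$ at all times. Call a pair *bad* if it is close and $\{i,j\}$ fails to be a cluster at some time in $[0,T]$. All other pairs are *good*.

For a bad pair, a third centre $X_k$ comes within $2d$ of $X_i$, so $r_{ik}\preceq d$. By (11),
$$\sum_{(i,j)\text{ bad}}r_{ij}^{-3}\preceq\eta^6N^2.\tag{22}$$

**Lemma 7.** *For a good close pair, $z=X_{ij}/a$ satisfies*
$$\dot z=V(z,\nabla u_0(t,Y_i))+\tilde O(\eta^{5/2}).\tag{23}$$
*For every good pair,*
$$|\xi_i-\xi_j|\le Ca+\eta^{1/4}r_{ij}.\tag{24}$$

*Proof.* Let $J=\{i,j\}$ be good and close. Put $h=\hat u-q_{J^c}$ and $A=\nabla u_0(t,Y_i)$. By (12), $u_N=h-Q_Jh$. By (15) and (18), $|\nabla h-A|\preceq\eta^3$ on $\{r_J\le d/2\}$. This set contains the convex hull of the two balls, so
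$$h^a(X_i)-h^a(X_j)=AX_{ij}+\tilde O(\eta^3|X_{ij}|).$$
Lemma 3(b) and the bound $|z|\preceq\eta^{-1/2}$ give (23).

By Lemma 3(d), it follows that $\dot X_{ij}=AX_{ij}+O(a)$. Also $\dot Y_{ij}=AY_{ij}+O(r_{ij}^2)$, and $r_{ij}^2\le a$. Hence $|\xi_i-\xi_j|\lesssim a$.

If the pair is not close, then $a\le\eta^{1/2}r_{ij}$, and (24) follows from (19). ∎

Write $\pi_N^t[\psi]=(N^2a^3)^{-1}\sum_{i,j}\psi(X_i,X_{ij}/a)$. The next statement contains part (i) of the theorem.

**Proposition 8.** *Let $\mathcal F$ be a family of functions on $\mathbb T^3\times\{|z|>2\}$. Suppose that they are uniformly bounded, are equicontinuous on compact sets, and vanish for $|z|>R$. Then $\pi_N^t[\psi]\to\iint\psi\rho_0^2g$ in probability, uniformly in $t\le T$ and $\psi\in\mathcal F$.*

*Proof.* Constants here may depend on $\mathcal F$. Let $\psi_t(y,z)=\psi(\Phi_ty,Z_t(y,z))$. We compare $\pi_N^t[\psi]$ with $\pi_N^0[\psi_t]$ term by term.

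A pair contributing to either sum has $r_{ij}\preceq a$. By (22), bad pairs therefore contribute $\tilde O(\eta^6)$. By (13) and (24), a contributing good pair has $r_{ij}\le R'a$ for a fixed $R'$, so it is close.

Fix a small $\sigma>0$. By Lemma 1(a), the pairs with $r_{ij}<(2+\sigma)a$ have expected total weight $O(\sigma)$. For initial separations in $[2+\sigma,R']$, the trajectories $Z_t$ remain in a compact subset of $\{|z|>2\}$, near which $V$ is Lipschitz. For the corresponding good pairs, (23) gives, uniformly,
$$X_{ij}(t)/a=Z_t\big(X_i(0),X_{ij}(0)/a\big)+o(1).$$
Also $X_i=Y_i+o(1)$. Letting $N\to\infty$ and then $\sigma\to0$, we get $\pi_N^t[\psi]-\pi_N^0[\psi_t]\to0$ in probability, uniformly.

By Lemma 1(b), $\pi_N^0[\psi]\to\iint\psi\,(\rho^{\rm in})^2$ for each continuous compactly supported $\psi$. After cutting off the layer $|z|<2+\sigma$, again at cost $O(\sigma)$, the functions $\psi_t$ have a common compact support and form a precompact family in the uniform norm. Hence, uniformly,
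$$\pi_N^0[\psi_t]\to\iint\psi_t\,(\rho^{\rm in})^2=\iint\psi\,\rho_0^2\,g.\qquad∎$$

## 6. The particle stress

In Sections 6 and 7, $v\in H$ satisfies $\|v\|_{C^{1,2/3}}\le1$. All estimates are uniform in such $v$ and in $t\le T$. Define
$$\mathcal L(x)=\begin{cases}\mathcal M(x/a),&2a<|x|\le d,\\-sa^3\mathcal K(x),&|x|>d,\end{cases}\qquad I_N=\frac1{N^2a^3}\sum_{i,j}Dv(X_i):\mathcal L(X_{ij})Du_0(X_j).$$
By Lemma 3(d) and the bound $a^3\le(a/d)^4$,
$$|\mathcal L(x)|\lesssim(a/|x|)^3,\qquad|\mathcal L(x)+sa^3\mathcal K(x)|\lesssim(a/|x|)^4.\tag{25}$$

**Proposition 9.** *We have*
$$\langle q,v\rangle=5\phi\int\tilde\rho\,D\tilde u:Dv+\frac{15}{4\pi}\phi^2I_N+\tilde O(\eta\phi^2).$$

*Proof.* Summing (12) over clusters gives
$$\langle q,v\rangle=\sum_J\langle Q_J\hat u,v\rangle-\sum_{J\ne J'}\langle q_{J'},Q_Jv\rangle.\tag{26}$$
By (9) and (17), $\nabla\hat u$ and $\nabla v$ oscillate by $O(\phi^3)$ on balls of radius $\varepsilon$. So Lemma 3 applies with $\kappa\asymp\phi^3$.

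*The first sum.* Each cluster of three or more particles contains a triple with $|X_{ij}|,|X_{ik}|\le d$. By (21), there are $\tilde O(\eta^{12}N)$ such triples. By Lemma 2(a), each such cluster contributes $\tilde O(a^3)$. Their total is $\tilde O(\eta^{12}\phi)=\tilde O(\eta^3\phi^2)$.

The remaining clusters are evaluated by Lemma 3(a),(b), where we use that $\mathcal M$ is even. Adding the corresponding one- and two-particle terms for the larger clusters costs another $\tilde O(\eta^3\phi^2)$. The first sum in (26) is therefore
$$sa^3\sum_i(D\hat u:Dv)(X_i)+sa^3\sum_{|X_{ij}|\le d}Dv(X_i):\mathcal M(X_{ij}/a)D\hat u(X_j)+\tilde O(\eta^3\phi^2).$$

*The second sum.* For $h\in\operatorname{ran}Q_{J'}$, Lemma 2 gives
$$|\langle h,Q_Jv\rangle|\le\|Q_Jh\|\,\|Q_Jv\|\preceq a^{9/2}\|h\|\max_{i\in J,\,j\in J'}|X_{ij}|^{-3}.$$
By (12) and (15), $\|q_{J'}-Q_{J'}\hat u\|\preceq a^{3/2}\eta^3$. By (21), replacing $q_{J'}$ with $Q_{J'}\hat u$ thus costs $\tilde O(\eta^3\phi^2)$.

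By the second bound in (21), the terms in which $J$ or $J'$ is not a singleton total $\tilde O(\eta^6\phi^2)$. Apply Lemma 3(c) to the remaining terms, where $a/r\le\eta$. Then restore the omitted pairs, using (21) again. The second sum in (26) becomes
$$s^2a^6\sum_{|X_{ij}|>d}Dv(X_i):\mathcal K(X_{ij})D\hat u(X_j)+\tilde O(\eta\phi^2).$$

In both pair sums, replacing $\hat u$ by $u_0$ costs $\tilde O(\phi^3)$, by (18) and (21). By (17),
$$\frac1N\sum_i(D\hat u:Dv)(X_i)=\int\tilde\rho\,D\tilde u:Dv+O(\phi^3+N^{-2/15}).$$
Finally, $sNa^3=5\phi$ and $sN^2a^6=\frac{15}{4\pi}\phi^2$. ∎

**Proposition 10.** *In probability, and uniformly in $t$ and $v$, $\frac{15}{4\pi}I_N\to\int\Sigma:Dv$, where*
$$\Sigma=2\rho_0^2\,\mu_2Du_0-25\,\rho_0\,\mathcal T(\rho_0Du_0).$$

*Proof.* Fix a large $R$. Split $I_N$ into a near and a far part by inserting $\chi_R(X_{ij}/a)$ and $1-\chi_R(X_{ij}/a)$.

*Step 1: the near part.* Replace $Du_0(X_j)$ by $Du_0(X_i)$, at cost $\tilde O(Ra)$. Proposition 8 then gives the limit
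$$\int\rho_0^2\,Dv:\Big(\int\chi_R\mathcal Mg\,dz\Big)Du_0\,dx.\tag{27}$$

*Step 2: replacing $X$ by $Y$ in the far part.* Let $\mathcal K_R(x)=(1-\chi_R(x/a))\mathcal K(x)$. Then $|\nabla\mathcal K_R(x)|\lesssim|x|^{-4}$, uniformly in $R$. We claim that, for a good pair,
$$\big|(1-\chi_R(X_{ij}/a))\,a^{-3}\mathcal L(X_{ij})+s\mathcal K_R(Y_{ij})\big|\lesssim ar_{ij}^{-4}\mathbf 1_{r_{ij}\ge cRa}+\eta^{1/4}r_{ij}^{-3},$$
where $c>0$ is a small constant independent of $R$.

If $r_{ij}<cRa$, both terms on the left vanish, by (24). Otherwise, (24) gives $|\xi_i-\xi_j|\le|Y_{ij}|/2$ when $R$ is large. The claim then follows from (24), (25) and the mean value theorem.

Sum over pairs and divide by $N^2$. The first term on the right gives a random variable $S_{N,R}$ that depends only on the initial data. By Lemma 1(a), $\mathbb ES_{N,R}\lesssim1/R$. The second term gives $\tilde O(\eta^{1/4})$.

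Bad pairs contribute $\tilde O(\eta^6)$, by (19) and (22). Moving the arguments of $Dv$ and $Du_0$ from $X$ to $Y$ costs $\tilde O(\phi^{2/3})$. The far part is thus
$$-s\int Dv:d\nu_t+O(S_{N,R})+o(1),\qquad\nu_t=N^{-2}\sum_{i,j}\mathcal K_R(Y_{ij})Du_0(Y_j)\,\delta_{Y_i}.$$

*Step 3: the limit of $\nu_t$.* The $n$-th Fourier coefficient of $\nu_t$ is a sum over initial positions, as in Lemma 1(b), with kernel
$$k_t(x,y)=e^{-2\pi \mathrm i\,n\cdot\Phi_tx}\,\mathcal K_R(\Phi_tx-\Phi_ty)\,Du_0(t,\Phi_ty).$$
For large $R$,
$$|k_t|+|\partial_tk_t|\lesssim(1+|n|)\,|x-y|^{-3}\mathbf 1_{|x-y|>2a}.$$
Moreover, $\iint k_t\,\rho^{\rm in}\otimes\rho^{\rm in}$ is the $n$-th Fourier coefficient of $\bar\nu_t=\rho_0\,\mathcal K_R*(\rho_0Du_0)$. Apply Lemma 1(b) to $k_t$ and $\partial_tk_t$, use Sobolev's inequality in $t$, and sum over $n$. This gives
$$\mathbb E\sup_{t\le T}\|\nu_t-\bar\nu_t\|_{H^{-3}}^2\preceq\phi.$$

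On $\mathcal G$, both measures have total variation $\tilde O(1)$. Mollifying $Dv$ at scale $\eta$ therefore yields
$$\mathbb E\Big[\mathbf 1_{\mathcal G}\sup_{t,v}\Big|\int Dv:d(\nu_t-\bar\nu_t)\Big|\Big]\preceq\eta^{2/3}+\eta^{-3}\phi^{1/2}\lesssim\eta^{2/3}.$$
Since $Ra\to0$, (10) gives $\bar\nu_t\to\rho_0(\mathcal T-\frac15)(\rho_0Du_0)$ uniformly.

Let $N\to\infty$ and then $R\to\infty$. By (6), $\frac{15}{4\pi}$ times (27) tends to $\int\rho_0^2\,Dv:(2\mu_2-5)Du_0$. Since $\frac{15}{4\pi}s=25$, the far part contributes $-25\int\rho_0\,Dv:(\mathcal T-\frac15)(\rho_0Du_0)$. The sum of the two is $\int\Sigma:Dv$. ∎

## 7. Proof of part (ii)

Define
$$\mathcal E(\rho,v)=\langle\mathsf u[\rho],v\rangle-5\phi\int\rho\,D\mathsf u[\rho]:Dv-\phi^2\int\Sigma:Dv .$$
By (17) and Propositions 9 and 10, there are random variables $\beta_N\to0$ in probability such that, for all $t$ and $v$,
$$|\langle u_N,v\rangle-\mathcal E(\tilde\rho,v)|\le\beta_N\phi^2.\tag{28}$$

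Let $(\bar\rho,\bar u)$ be a weak solution of (7). By [15], the divergence-free field $\bar u\in L^\infty(0,T;H)$ has a volume-preserving flow $\bar\Phi_t$, and $\bar\rho(t)\circ\bar\Phi_t=\rho_N^{\rm in}$. In particular, $\bar\rho$ is uniformly bounded and belongs to $C([0,T];L^1)$. The Stokes equation then defines $\bar u$ at every time, and it reads
$$D\bar u=D\mathsf u[\bar\rho]-\mathcal T\big((5\phi\bar\rho+2\phi^2\bar\rho^2\mu_2)D\bar u\big).$$
Its Neumann series converges in $L^2$ and in $L^9$. By the inequalities of Korn and Morrey,
$$\|\bar u-\mathsf u[\bar\rho]\|_{C^{2/3}}\lesssim\phi.\tag{29}$$
The Gronwall argument used for (18) now gives $\|\bar\rho-\rho_0\|_\infty\lesssim\phi$. Keep the terms of the series up to order $\phi^2$, and replace $\bar\rho$ by $\rho_0$ in those of order $\phi^2$. We obtain
$$\langle\bar u,v\rangle=\mathcal E(\bar\rho,v)+O(\phi^3).\tag{30}$$

Let $\omega(t)=\int|\Psi_t-\bar\Phi_t|\,dy$, so that $W_1(\tilde\rho,\bar\rho)\lesssim\omega$. Let $h\in H$ satisfy $Dh=\mathcal T(\bar\rho Dv)$. Then $\|h\|_{C^{2/3}}\lesssim1$, and
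$$\mathcal E(\tilde\rho,v)-\mathcal E(\bar\rho,v)=\int(\tilde\rho-\bar\rho)\big[\mathbf b\cdot v-5\phi\,(D\tilde u:Dv+\mathbf b\cdot h)\big]=O(\omega+\phi\,\omega^{2/3}).$$
By Young's inequality, $\phi\,\omega^{2/3}\le\omega+\phi^3$. In (28) and (30), take $v$ to be a fixed multiple of $G*F$, where $\|F\|_\infty\le1$. By duality,
$$\|u_N-\bar u\|_{L^1}\lesssim\omega+(\beta_N+\phi)\phi^2.\tag{31}$$

We have $\|u_N^a-u_N\|_{L^1}\lesssim a$, and $\Psi_t$ preserves volume. Using (29) and (31),
$$\dot\omega\le\|u_N^a-\bar u\|_{L^1}+\int|\bar u\circ\Psi_t-\bar u\circ\bar\Phi_t|\lesssim\omega+(\beta_N+\phi)\phi^2 .$$
Since $\omega(0)=0$, Gronwall's lemma gives $\omega\lesssim(\beta_N+\phi)\phi^2$ on $[0,T]$. Together with (17) and (31), this proves (ii) and completes the proof of the theorem. ∎

## 8. The steady coefficient of Batchelor and Green

Write $z=rn$ with $|n|=1$. By symmetry, for symmetric trace-free $E$,
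$$V(z,E)=Ez-\big[\mathcal A(r)\,n\otimes n+\mathcal B(r)(1-n\otimes n)\big]Ez .$$
Following [2], set
$$p(r)=\frac1{1-\mathcal A(r)}\exp\int_r^\infty\frac{3(\mathcal B-\mathcal A)(\tau)}{\tau(1-\mathcal A(\tau))}\,d\tau,\qquad\mathcal J(r)=\tfrac15\operatorname{tr}\mathcal M(z).$$
The classical tables and asymptotics for two spheres [1, 2, 19] give
$$\mathcal A<1\text{ on }(2,\infty),\qquad\sup\mathcal B<1,\qquad p-1\in L^1(\{|z|>2\}).\tag{32}$$
We do not reprove (32), and we use it only in the next statement.

**Corollary.** *Assume (32). Suppose that along a trajectory of $u_0$, the gradient $\nabla u_0$ equals a constant symmetric matrix $E\ne0$ for all $t\ge0$. Then, along that trajectory,*
$$\lim_{t\to\infty}\mu_2=\frac52+\frac{15}2\int_2^\infty\mathcal J(r)\,p(r)\,r^2\,dr .$$

*Proof.* The equation $\dot z=V(z,E)$ reads
$$\dot n=(1-\mathcal B)\big(En-(n\cdot En)n\big),\qquad\dot r=(1-\mathcal A)\,r\,(n\cdot En).$$
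For almost every initial direction, $n\cdot En$ tends to the largest eigenvalue of $E$, which is positive. Hence $|Z_t|\to\infty$ almost everywhere.

The definition of $p$ gives $(r^3(1-\mathcal A)p)'=3r^2(1-\mathcal B)p$, which says that $\operatorname{div}(pV)=0$. So $(g-p)\,dz$ is the image of $(1-p)\,dz$ under $Z_t$. By dominated convergence,
$$\int\mathcal M\,(g-p)\,dz=\int\mathcal M(Z_t)\,(1-p)\,dz\to0 .$$
By isotropy, the spherical mean of $\mathcal M$ is the scalar $\mathcal J(r)$, and it is $O(r^{-4})$ by Lemma 3(d). Inserting this in (6) gives the result. ∎

This limit is the expression that Batchelor and Green evaluated as $7.6$. Later computations give about $6.95$ [19]. At time zero, $\mu_2$ is the same expression with $p$ replaced by $1$, which is about $5$. The difference between the two values is due to the microstructure created by the flow.

## References

1. G. K. Batchelor, J. T. Green, The hydrodynamic interaction of two small freely-moving spheres in a linear flow field, *J. Fluid Mech.* 56 (1972), 375–400.
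2. G. K. Batchelor, J. T. Green, The determination of the bulk stress in a suspension of spherical particles to order $c^2$, *J. Fluid Mech.* 56 (1972), 401–427.
3. D. Gérard-Varet, M. Hillairet, Analysis of the viscosity of dilute suspensions beyond Einstein's formula, arXiv:1905.08208.
4. D. Gérard-Varet, A. Mecherbet, On the correction to Einstein's formula for the effective viscosity, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 39 (2022), 87–119.
5. D. Gérard-Varet, Derivation of Batchelor–Green formula for random suspensions, arXiv:2008.06324.
6. M. Duerinckx, A. Gloria, On Einstein's effective viscosity formula, arXiv:2008.03837.
7. R. M. Höfer, Sedimentation of inertialess particles in Stokes flows, *Comm. Math. Phys.* 360 (2018), 55–101.
8. A. Mecherbet, Sedimentation of particles in Stokes flow, arXiv:1806.07795.
9. R. M. Höfer, R. Schubert, Propagation of chaos for first-order mean-field systems with non-attractive moderately singular interaction, arXiv:2509.14022.
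10. A. Mecherbet, A model for suspension of clusters of particle pairs, arXiv:1907.02304.
11. R. M. Höfer, R. Schubert, The influence of Einstein's effective viscosity on sedimentation at very small particle volume fraction, arXiv:2008.04813.
12. M. Duerinckx, Semi-dilute rheology of particle suspensions: derivation of Doi-type models, arXiv:2302.01466.
13. D. Gérard-Varet, R. M. Höfer, Correction to Doi type models for suspensions, arXiv:2410.07702.
14. M. Duerinckx, A. Gloria, Effective viscosity of semi-dilute suspensions, arXiv:2301.00165.
15. R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, *Invent. Math.* 98 (1989), 511–547.
16. P.-L. Lions, *Mathematical Topics in Fluid Mechanics*, Vol. 1, Oxford University Press, 1996, Chapter 2.
17. M. Hillairet, T. Takahashi, Collisions in three-dimensional fluid structure interaction problems, *SIAM J. Math. Anal.* 40 (2009), 2451–2477.
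18. M. Hillairet, L. Sabbagh, Global solutions to coupled (Navier–)Stokes Newton systems in $\mathbb R^3$, *Asymptot. Anal.* (2023).
19. S. Kim, S. J. Karrila, *Microhydrodynamics: Principles and Selected Applications*, Butterworth–Heinemann, 1991.
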